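\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\pr}{\mathbb P}
\newcommand{\af}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\chr}{char}

\title{The number of linear spaces and of low degree subvarieties on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a smooth hypersurface of degree $d\geq 3$ in $\pr^{2m+1}$
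contains at most $C(m)\,d^{m+1}$ linear spaces of dimension $m$, in
characteristic zero or greater than $d$. The Fermat hypersurface shows that
the exponent is optimal. This determines the order of growth of the maximal
number in every dimension, extending the theorem of Clebsch on lines on
surfaces. The same argument bounds the number of components of the Fano scheme
of an arbitrary projective variety, and the number of middle dimensional
subvarieties of bounded degree on a smooth hypersurface.
\end{abstract}

\medskip

{\small {\it MSC 2020:} Primary 14J70, Secondary 14N20, 14C05, 13D40}

\bigskip

\section{Introduction and preliminaries}

A smooth complex hypersurface $X\subset\pr^{2m+1}$ of degree $d\geq 3$ contains
only finitely many linear spaces of dimension $m$, or {\it $m$-planes}
(Starr, \cite{Starr}). Set
$$
\nu_m(d)=\max_X\ \#\{m\mbox{-planes contained in }X\},
$$
the maximum being taken over all such hypersurfaces. Few values are known:
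for instance $\nu_1(3)=27$, $\nu_1(4)=64$ (\cite{Segre}) and $\nu_2(3)=405$
(\cite{DIO}). This paper is concerned with the growth of $\nu_m(d)$ for fixed
$m$. The Fermat hypersurface gives
\begin{equation}\label{fermat}
\nu_m(d)\geq (2m+1)!!\; d^{m+1},
\end{equation}
while B\'ezout's theorem on the Grassmannian only gives
$\nu_m(d)=O(d^{(m+1)^2})$. The closest earlier upper bounds are these.

\medskip

\noindent{\it (Clebsch \cite{Clebsch}, Segre \cite{Segre}, Bauer-Rams \cite{BR})
For surfaces, $\nu_1(d)\leq d(11d-24)$, and more precisely
$\nu_1(d)\leq 11d^2-30d+18$.}

\medskip

\noindent{\it (Patel-Riedl-Smith-Tseng \cite{PRST})
For fourfolds, $\nu_2(d)=O(d^4)$.}

\medskip

Thus the exponent in (\ref{fermat}) is the right one for $m=1$. As far as we
know, the right exponent had not been determined for any $m\geq2$. Our main
result determines it for all $m$. We work over an algebraically closed field
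$K$.

\begin{theorem}\label{main}
Let $X\subset\pr^{2m+1}$ be a smooth hypersurface of degree $d\geq3$, with
$m\geq1$, and suppose that $\chr K=0$ or $\chr K>d$. Put $N=m^2+3m+1$. Then the
number of $m$-planes in $X$ is at most
$$N^{N^2}d^{m+1}.$$
In particular $\nu_m(d)$ has order of magnitude $d^{m+1}$.
\end{theorem}

The exponent is wrong in characteristic $d-1$ (Example \ref{hermitian}). The
constant is very large, so that for fourfolds the theorem improves on
\cite{PRST} only when $d$ is large. We do not determine the best constant.

Theorem \ref{main} is a special case of an inequality which needs no smoothness.
Let $F_k(X)$ denote the Fano scheme of $k$-planes in $X$.

\begin{theorem}\label{fano}
Let $X\subseteq\pr^n$ be a closed subset of pure dimension $r$, which is the
zero set of forms of degree at most $d$. Suppose that $\chr K=0$ or $\chr K>d$.
Let $1\leq k<n$ and $N=n+k(n-k)$. For each irreducible component $F_i$ of
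$F_k(X)$ let $X_i\subseteq X$ be the union of the $k$-planes of $F_i$. Then
$$
\sum_i \deg X_i\cdot d^{\dim X_i}\ \leq\ N^{N^2}\deg X\cdot d^{r}.
$$
Hence $F_k(X)$ has at most $N^{N^2}\deg X\cdot d^{r-k}$ irreducible components.
\end{theorem}

For hypersurfaces this gives $O(d^{n-k})$ components, and this order is attained
for all $n$ and $k$ (Example \ref{sharp}). Linear spaces can be replaced by the
members of any fixed family of varieties (Theorem \ref{families}), with the
following consequence.

\begin{theorem}\label{bounded}
Suppose that $\chr K=0$. For all $m,e\geq1$ there is a constant $C(m,e)$ such
that a smooth hypersurface of degree $d\geq 4me$ in $\pr^{2m+1}$ contains at
most $C(m,e)\,d^{m+1}$ irreducible subvarieties of dimension $m$ and degree at
most $e$.
\end{theorem}

For $m=1$, estimates of this kind come from the flecnode polynomial and from
its generalization by Guth and Zahl \cite{GZ}: one equation of degree $O(d)$
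cuts out on the surface a curve containing all the curves to be counted. In
higher dimension one has to cut several times. The intermediate varieties are
singular and have degree much larger than $d$, and the difficulty is to keep the
degree of each new equation linear in $d$.

\medskip

Section 2 deals with this difficulty in a general setting. We bound the degrees
of the maximal subvarieties of a given algebraic set which are invariant under
a family of polynomial vector fields (Theorem \ref{zero}). Cutting down by
derivatives is the method of the zero estimates of transcendence theory
(Nesterenko \cite{Nes}, Philippon \cite{Phi}; see also \cite{Bin}). We find the
equation to be differentiated by comparing the Hilbert function bounds of
Chardin \cite{Cha} and Chardin-Philippon \cite{CP}. Amoroso and Viada \cite{AV}
used this comparison to separate a variety from a translate; here it separates
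a variety from a first order thickening.

In Section 3 we apply the estimate to the space of pointed $k$-planes, with the
vector fields that move the point inside its plane. The equations have degree
$O(d)$ in the point but bounded degree in the plane. For this reason the
dimension of the Grassmannian does not appear in the exponent of $d$.

\medskip

The degree of a closed subset of $\af^N$ is the sum of the degrees of the
projective closures of its irreducible components, with their reduced
structure. We use B\'ezout's inequality in the form
$$
\deg\big(Y\cap V(h)\big)\leq\delta\deg Y
\qquad\mbox{for }\ \deg h\leq\delta,\ \ \delta\geq1 .
$$

\section{A zero estimate and the degree of invariant subvarieties}

Let $A$ be the polynomial ring over $K$ in $N\geq2$ variables. For an ideal $I$
we write $I_{\leq t}$ for the space of its elements of degree at most $t$, and
we put $H_I(t)=\dim_K A_{\leq t}/I_{\leq t}$.

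Let $S\subseteq A$ be a set of polynomials and $\cD$ a set of $K$-derivations
of $A$. Define
$$
T=T(S,\cD)=V\big(D_1\cdots D_jf\ :\ f\in S,\ j\geq0,\ D_1,\dots,D_j\in\cD\big)
\subseteq\af^N .
$$
An irreducible closed set $Z$ is {\it invariant} if $D(I(Z))\subseteq I(Z)$ for
all $D\in\cD$. An invariant subvariety of $V(S)$ is contained in $T$.

\begin{theorem}\label{zero}
Let $\delta\geq1$ be an integer. Suppose that the elements of $S$ and the
coefficients of the elements of $\cD$ have degree at most $\delta$. Then for
every closed subset $W\subseteq\af^N$ of pure dimension
$$
\sum_Z\deg Z\cdot\delta^{\dim Z}\ \leq\ N^{N^2}\deg W\cdot\delta^{\dim W},
$$
where $Z$ runs over the irreducible components of $T$ which are invariant and
contained in $W$.
\end{theorem}

The proof uses the following upper bound.

\medskip

\noindent{\it (Chardin \cite{Cha}) If $Y\subseteq\af^N$ is irreducible of
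dimension $r$, then for all $t\geq1$}
\begin{equation}\label{upper}
H_{I(Y)}(t)\leq\deg Y\cdot\binom{t+r}{r}.
\end{equation}

We also need a lower bound for non-reduced structures. The next two lemmas are
a version of the results of \cite{CP}. We give short proofs, valid in any
characteristic, based on the Bezoutian determinant (cf. \cite{SS}).

\begin{lemma}\label{interpolation}
Let $L$ be a field and let $f_1,\dots,f_c\in L[y_1,\dots,y_c]$ have degree at
most $\delta$. Let $R$ be the product of the local rings of the scheme
$V(f_1,\dots,f_c)$ at its isolated points. Then $R$ is spanned over $L$ by the
monomials of degree at most $c(\delta-1)$.
\end{lemma}

\begin{proof}
We may assume that $L$ is algebraically closed. The ring $R$ is a finite
dimensional quotient of $L[y]$. Write
$$
f_i(y)-f_i(z)=\sum_j a_{ij}(y,z)(y_j-z_j),\qquad \deg a_{ij}\leq\delta-1,
$$
and let $\Delta$ be the image of $\det(a_{ij})$ in $R\otimes_LR$. Consider
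$$
I=\{(1\otimes\lambda)(\Delta)\ :\ \lambda\in\mathrm{Hom}_L(R,L)\}\subseteq R .
$$
Its elements are represented by polynomials of degree at most $c(\delta-1)$, so
it suffices to show that $I=R$. By Cramer's rule $y_j\Delta=z_j\Delta$ for all
$j$, and therefore $I$ is an ideal.

Suppose that $I$ lies in the maximal ideal $\fm$ of an isolated point $q$. Then
$\det(a_{ij}(q,z))$ is zero in $R$. On the other hand, the $f_i$ form a regular
sequence in the local ring of $\af^c$ at $q$, and
$f_i(z)=\sum_ja_{ij}(q,z)(z_j-q_j)$. By Wiebe's lemma
(\cite{BH}, Corollary 2.3.10), the determinant of this transition matrix
generates the socle of the Artinian ring $R_\fm$. So it is not zero, a
contradiction.
\end{proof}

\begin{lemma}\label{lower}
Let $Y\subset\af^N$ be irreducible of dimension $r$ and codimension $c\geq1$.
Let $\fp=I(Y)$, let $\fq$ be a $\fp$-primary ideal, and let $\ell$ be the length
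of $A_\fp/\fq A_\fp$. If $Y$ is an irreducible component of
$V(\fq_{\leq\delta})$, then for $t\geq c(\delta-1)$
$$
H_\fq(t)\geq\ell\deg Y\cdot\binom{t-c(\delta-1)+r}{r}.
$$
\end{lemma}

\begin{proof}
Choose general linear coordinates $x_1,\dots,x_r,y_1,\dots,y_c$, and put
$L=K(x_1,\dots,x_r)$. Then $K(Y)$ has degree $\deg Y$ over $L$, so that
$$R'=L[y]/\fq L[y]=A_\fp/\fq A_\fp$$
has dimension $\ell\deg Y$ over $L$. By the hypothesis, $c$ general elements
$f_1,\dots,f_c$ of $\fq_{\leq\delta}$ form a system of parameters of $A_\fp$.
Thus $\fp$ defines an isolated point of $V(f_1,\dots,f_c)\subseteq\af^c_L$, and
$R'$ is a quotient of the local ring at this point. By Lemma
\ref{interpolation}, $R'$ has an $L$-basis made of monomials in $y$ of degree at
most $c(\delta-1)$. The products of these monomials with the monomials in $x$ of
degree at most $t-c(\delta-1)$ are linearly independent over $K$ modulo $\fq$.
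\end{proof}

\begin{proposition}\label{separate}
Let $Y\subset\af^N$ be an irreducible component of the zero set of some
polynomials of degree at most $\delta$, and let $\fp=I(Y)$. Let $D$ be a
$K$-derivation with $D\fp\not\subseteq\fp$. Then there is $g\in\fp$ such that
$$Dg\notin\fp\qquad\mbox{and}\qquad\deg g\leq\tfrac12N^2\delta.$$
\end{proposition}

\begin{proof}
Let $r=\dim Y$ and $c=N-r$; note that $c\geq1$. If $r=0$, then $\fp$ is
generated in degree one, and one of these generators will do. Assume $r\geq1$
and put
$$\fq=\{g\in\fp\ :\ Dg\in\fp\}.$$
This is the kernel of the ring homomorphism
$A\to K(Y)[\varepsilon]/(\varepsilon^2)$ given by $g\mapsto g+\varepsilon Dg$,
so it is a $\fp$-primary ideal. The derivation $D$ induces a non-zero
$A_\fp$-linear map $\fp A_\fp\to K(Y)$ with kernel $\fq A_\fp$. Hence
$A_\fp/\fq A_\fp$ has length $2$.

If $\fq_{\leq\delta}\neq\fp_{\leq\delta}$ we are done. Otherwise $Y$ is a
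component of $V(\fq_{\leq\delta})$, and Lemma \ref{lower} applies. Put
$\mu=c(\delta-1)$ and $t=2rc\delta$. Using also (\ref{upper}), we get
$$
\frac{H_\fq(t)}{H_\fp(t)}\ \geq\ 2\prod_{j=1}^r\Big(1-\frac{\mu}{t+j}\Big)
\ \geq\ 2\Big(1-\frac{r\mu}{t+1}\Big)\ >\ 1 .
$$
So $\fq_{\leq t}\neq\fp_{\leq t}$. It remains to observe that $2rc\leq N^2/2$.
\end{proof}

The varieties met in the proof of Theorem \ref{zero} need not be components of
zero sets of polynomials of low degree. We therefore apply Proposition
\ref{separate} to a larger variety, chosen by the pigeonhole principle.

\begin{proposition}\label{cut}
Keep the hypotheses of Theorem \ref{zero}. Let $Y\subseteq\af^N$ be any
irreducible closed set of codimension $c$ which is not contained in $T$. Then
there is a polynomial $h$ of degree at most $N^{2c}\delta$ which does not vanish
on $Y$, but vanishes on every invariant subvariety of $Y\cap T$.
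\end{proposition}

\begin{proof}
If some $f\in S$ does not vanish on $Y$, take $h=f$. So assume
$S\subseteq I(Y)$. Since $Y\not\subseteq T$, the set $S$ has a non-zero element,
and $c\geq1$. For $0\leq i\leq c$ put
$$t_i=N^{2i}\delta,\qquad V_i=V\big(I(Y)_{\leq t_i}\big),$$
so that $V(S)\supseteq V_0\supseteq\dots\supseteq V_c\supseteq Y$. Let $r_i$ be
the largest dimension of a component of $V_i$ containing $Y$. Then
$$N-1\geq r_0\geq r_1\geq\dots\geq r_c\geq N-c,$$
and hence $r_i=r_{i+1}$ for some $i<c$. Let $Y'$ be a component of $V_{i+1}$ of
dimension $r_{i+1}$ which contains $Y$. By the choice of $i$, it is also a
component of $V_i$.

The variety $Y'$ lies in $V(S)$ and not in $T$, so it is not invariant. By
Proposition \ref{separate} there are $D\in\cD$ and $g\in I(Y')$, with
$\deg g\leq N^2t_i/2$, such that $h=Dg$ does not vanish on $Y'$. We have
$$\deg h\leq\tfrac12N^2t_i+\delta\leq t_{i+1}\leq N^{2c}\delta .$$
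If $h$ vanished on $Y$, it would be one of the equations of $V_{i+1}$, and would
vanish on $Y'$. Thus $h$ does not vanish on $Y$. Finally, if $Z\subseteq Y$ is
invariant, then $g\in I(Z)$, and so $h\in I(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Let $\cZ$ be the set of components occurring in the sum, and let $c_0$ be the
codimension of $W$. For a finite set $\cY$ of irreducible varieties put
$|\cY|=\sum_{Y\in\cY}\deg Y\cdot\delta^{\dim Y}$. We construct, for
$c_0\leq c\leq N$, finite sets $\cY_c$ of irreducible varieties of codimension
$c$, such that every $Z\in\cZ$ of codimension at least $c$ lies in a member of
$\cY_c$.

Let $\cY_{c_0}$ be the set of components of $W$. Suppose that $\cY_c$ is given.
For each $Y\in\cY_c$ not contained in $T$, choose $h_Y$ as in Proposition
\ref{cut}. Let $\cY_{c+1}$ consist of the components of all the sets
$Y\cap V(h_Y)$. Suppose that $Z\in\cZ$ has codimension greater than $c$ and lies
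in $Y\in\cY_c$. Then $Y\not\subseteq T$, because $Z$ is a component of $T$.
Hence $Z\subseteq Y\cap V(h_Y)$, as required.

B\'ezout's inequality gives $|\cY_{c+1}|\leq N^{2c}|\cY_c|$. Therefore
$|\cY_c|\leq N^{N(N-1)}|\cY_{c_0}|$ for all $c$. Each $Z\in\cZ$ of codimension
$c$ is itself a member of $\cY_c$, and so
$$
|\cZ|\leq(N+1)N^{N(N-1)}|\cY_{c_0}|\leq N^{N^2}\deg W\cdot\delta^{\dim W}.
\qedhere
$$
\end{proof}

In the applications some of the variables are parameters, and they occur with
bounded degree. Write $\af^N=\af^n\times\af^M$, with coordinates $(x,u)$, and
fix an integer $d\geq1$ which is not zero in $K$. Give each $x_j$ weight $1$ and
each $u_j$ weight $d$. The {\it weight} of a polynomial is the largest weight of
its monomials. For $Z\subseteq\af^N$, let $Z'$ be the closure of its projection
to $\af^n$.

\begin{corollary}\label{parameters}
Let $b\geq1$ be an integer. Suppose that every $D\in\cD$ has the form
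$\sum_ja_j(x,u)\,\partial/\partial x_j$, and that the $a_j$ and the elements of
$S$ have weight at most $bd$. Let $X\subseteq\af^n$ be closed of pure dimension
$r$, with $T\subseteq X\times\af^M$. Then
$$
\sum_Z\deg Z'\cdot d^{\dim Z'}\ \leq\ N^{N^2}b^N\deg X\cdot d^{r},
$$
where $Z$ runs over the invariant irreducible components of $T$.
\end{corollary}

\begin{proof}
Choose $\alpha_1,\dots,\alpha_M\in K$ such that no component of $T$ lies in one
of the hyperplanes $u_j=\alpha_j$. The map
$$
\rho\colon\af^N\longrightarrow\af^N,\qquad
\rho(x,y)=(x,\ y_1^d+\alpha_1,\dots,y_M^d+\alpha_M)
$$
is finite and flat of degree $d^M$, and it is \'etale over the complement
$\Omega$ of these hyperplanes. It turns polynomials of weight at most $bd$ into
polynomials of degree at most $bd$. Each $D\in\cD$ lifts to
$\widetilde D=\sum_j\rho^*(a_j)\,\partial/\partial x_j$, and
$\widetilde D\rho^*=\rho^*D$. Hence $T(\rho^*S,\widetilde\cD)=\rho^{-1}(T)$.

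Let $Z$ be an invariant component of $T$. By flatness every component of
$\rho^{-1}(Z)$ maps onto $Z$, and by finiteness it is a component of
$\rho^{-1}(T)$. At its generic point $\rho$ is \'etale, so that its ideal is
generated there by $\rho^*I(Z)$. It is therefore invariant. We apply Theorem
\ref{zero} with $\delta=bd$ and $W=X\times\af^M$, and obtain
\begin{equation}\label{upstairs}
\sum_Z\deg\rho^{-1}(Z)\cdot d^{\dim Z}\leq N^{N^2}b^N\deg X\cdot d^{r+M}.
\end{equation}

Now fix $Z$, and put $s=\dim Z'$ and $s'=\dim Z-s$. A system of $s$ general
affine linear equations in $x$ cuts out $\deg Z'$ general points of $Z'$. The
fibres of $Z$ over them have dimension $s'$. Adding $s'$ general affine linear
equations in $u$, we obtain a finite subset of $Z$ with at least $\deg Z'$
points in $\Omega$. Its inverse image has at least $d^M\deg Z'$ points. It is
cut out on $\rho^{-1}(Z)$ by $s$ equations of degree $1$ and $s'$ equations of
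degree $d$. Thus $d^M\deg Z'\leq d^{s'}\deg\rho^{-1}(Z)$, that is,
$$
\deg Z'\cdot d^{\dim Z'}\leq\deg\rho^{-1}(Z)\cdot d^{\dim Z-M}.
$$
Summing over $Z$ and using (\ref{upstairs}) gives the result.
\end{proof}

\section{Counting linear spaces and subvarieties of bounded degree}

\begin{proof}[Proof of Theorem \ref{fano}]
Consider the incidence variety
$$U=\{(q,\Lambda)\ :\ q\in\Lambda,\ \Lambda\in F_k(X)\}.$$
It is a $\pr^k$-bundle over $F_k(X)$. Its irreducible components are thus the
inverse images $U_i$ of the $F_i$, and $U_i$ projects onto $X_i$.

Choose general affine coordinates $x_1,\dots,x_n$ on $\pr^n$. For a matrix
$u=(u_{aj})$, with $1\leq a\leq k<j\leq n$, put
$$
v_a(u)=e_a+\sum_{j>k}u_{aj}e_j,\qquad
D_a=\frac{\partial}{\partial x_a}+\sum_{j>k}u_{aj}\frac{\partial}{\partial x_j},
$$
where $e_1,\dots,e_n$ is the standard basis. Let $\Lambda(x,u)$ be the $k$-plane
through $x$ with directions $v_1(u),\dots,v_k(u)$. The map
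$(x,u)\mapsto(x,\Lambda(x,u))$ identifies $\af^N=\af^n\times\af^{k(n-k)}$ with an
open subset of the variety of pointed $k$-planes. As the coordinates are
general, this open set meets every $U_i$.

Let $S$ consist of the affine equations of $X$ of degree at most $d$, and let
$\cD=\{D_1,\dots,D_k\}$. Since $d!\neq0$ in $K$, for $f\in S$ we have Taylor's
formula
$$
f\Big(x+\sum_at_av_a(u)\Big)=
\sum_{|\beta|\leq d}\frac{t^\beta}{\beta!}\,
(D_1^{\beta_1}\cdots D_k^{\beta_k}f)(x,u).
$$
The $D_a$ commute, and the derivatives of $f$ of order greater than $d$ are
zero. So $(x,u)\in T$ if and only if $\Lambda(x,u)\subseteq X$. In other words
$T=U\cap\af^N$, and the components of $T$ are the sets $U_i\cap\af^N$. Each of
them is preserved by the maps $(x,u)\mapsto(x+tv_a(u),u)$ for $t\in K$.
Differentiating at $t=0$, we see that it is invariant.

Corollary \ref{parameters} with $b=1$ now gives the inequality. The last
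assertion follows because $\dim X_i\geq k$.
\end{proof}

\begin{remark}\label{tangent}
Let $\Lambda=V(l_1,\dots,l_c)$ be a linear space of codimension $c$ in the
hypersurface $X=V(f)$, and write $f=\sum l_ig_i$. Recall that the tangent space
to the Fano scheme at $\Lambda$ is the space of $c$-tuples of linear forms
$(\lambda_1,\dots,\lambda_c)$ on $\Lambda$ with $\sum\lambda_i\,g_i|_\Lambda=0$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
We recall why $F_m(X)$ is finite (\cite{Starr}). In Remark \ref{tangent} we have
$c=m+1$. The forms $g_i|_\Lambda$ have no common zero on $\Lambda\cong\pr^m$,
because $X$ is smooth. They are therefore a regular sequence, and their syzygies
are generated by the Koszul ones. These have degree $d-1\geq2$, so the tangent
space is zero.

Thus every $m$-plane of $X$ is an irreducible component of $F_m(X)$. Theorem
\ref{fano}, with $n=2m+1$, $r=2m$, $k=m$ and $\deg X=d$, bounds their number by
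$N^{N^2}d^{m+1}$, where $N=2m+1+m(m+1)$. The lower bound (\ref{fermat}) is
recalled in Example \ref{sharp}.
\end{proof}

We pass to arbitrary families. Let $B$ be a reduced scheme of finite type over
$K$, and let $\cU\subseteq\pr^n\times B$ be a closed subscheme, flat over $B$.
Assume that the fibres $\cU_u$ are integral, of dimension $k$ and degree $e$,
with $1\leq k<n$. For a closed subset $X\subseteq\pr^n$, the set
$$B_X=\{u\in B\ :\ \cU_u\subseteq X\}$$
is closed, since $\cU\to B$ is open.

\begin{theorem}\label{families}
There is a constant $C$, depending only on the family $\cU$, with the following
property. Let $X\subseteq\pr^n$ be of pure dimension $r$ and be the zero set of
forms of degree at most $d$. Suppose that $\chr K=0$ or $\chr K>de$. For each
irreducible component $B_i$ of $B_X$, let $X_i$ be the closure of the union of
the $\cU_u$ with $u\in B_i$. Then
$$\sum_i\deg X_i\cdot d^{\dim X_i}\leq C\deg X\cdot d^r.$$
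\end{theorem}

\begin{proof}
Take a point $u_0\in B$, a smooth point $q_0$ of $\cU_{u_0}$, and affine
coordinates $x_1,\dots,x_n$ around $q_0$. Embed an affine neighbourhood $B'$ of
$u_0$ as a closed subset of some $\af^M$. After renumbering the coordinates,
there are polynomials $h_{k+1},\dots,h_n\in K[x,u]$ vanishing on
$\cU'=\cU\cap(\af^n\times B')$ such that
$$J=\det(\partial h_i/\partial x_j)_{k<i,j\leq n}$$
is not zero at $(q_0,u_0)$. Since $\cU\to B$ is open, we can choose $B'$ so small
that $\{J\neq0\}$ meets every fibre of $\cU'\to B'$. Finitely many such open
sets, independent of $X$, cover $B$. So it is enough to bound the sum over the
$B_i$ which meet $B'$.

For $1\leq a\leq k$ define a derivation $D_a$ by
$$
D_ag=\det\frac{\partial(g,h_{k+1},\dots,h_n)}{\partial(x_a,x_{k+1},\dots,x_n)} .
$$
Let $S$ consist of a fixed finite set of generators of the ideal of $\cU'$,
together with the affine equations of $X$ of degree at most $d$. The hypotheses
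of Corollary \ref{parameters} hold with an integer $b$ independent of $X$ and
$d$.

Let $(q,u)\in\cU'$ be a point with $J(q,u)\neq0$. Near $q$, the equations
$h_i(x,u)=0$ define a smooth variety of dimension $k$ containing $\cU_u$, and
hence equal to it. The functions $x_1,\dots,x_k$ are local coordinates on it.
Each $D_a$ kills the $h_i$, so it induces a derivation of the local ring of
$\cU_u$ at $q$, namely $J\,\partial/\partial x_a$. As $J$ is a unit, all the
iterated derivatives of a polynomial $f$ vanish at $(q,u)$ if and only if all
the partial derivatives of $f|_{\cU_u}$, of all orders, vanish at $q$.

This condition holds when $f$ vanishes on $\cU_u$. Conversely, suppose that it
holds for an equation $f$ of $X$. In characteristic zero we get $f|_{\cU_u}=0$
at once. In characteristic $p$ we get that $f|_{\cU_u}$ vanishes to order at
least $p>de$ at $q$. A divisor of degree at most $de$ has no point of
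multiplicity greater than $de$, so again $f|_{\cU_u}=0$. We have shown that
$$
T\cap\{J\neq0\}=\{(q,u)\in\cU'\ :\ u\in B_X,\ J(q,u)\neq0\}.
$$

The right hand side maps onto $B_X\cap B'$ by an open map with irreducible
fibres. Hence each $B_i$ which meets $B'$ gives its own irreducible component
$Z_i$ of $T$, and $Z_i'=X_i\cap\af^n$. If $g\in I(Z_i)$, then $g$ vanishes on
$\cU_u\cap\{J\neq0\}$ for all $u\in B_i\cap B'$, and so does $D_ag$. Thus $Z_i$
is invariant, and Corollary \ref{parameters} concludes the proof.
\end{proof}

To deduce Theorem \ref{bounded} we need to know that the subvarieties in
question cannot move.

\begin{proposition}\label{rigid}
Suppose that $\chr K=0$, and let $X=V(f)\subset\pr^{2m+1}$ be smooth of degree
$d\geq4me$. Then every flat family of integral subvarieties of $X$ of dimension
$m$ and degree $e$, over a smooth irreducible curve, is constant.
\end{proposition}

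\begin{proof}
Suppose that $(Z_t)_{t\in\Gamma}$ is a non-constant family. It sweeps out a
variety $Y\subseteq X$ of dimension $m+1$. We denote affine cones in $K^{2m+2}$
by a hat. A variety of degree $e$ is cut out scheme-theoretically, at its smooth
points, by forms of degree $e$ (\cite{Mum}, proof of Theorem 1). After shrinking
$\Gamma$, we can therefore choose forms $h_0,\dots,h_m$ of degree $e$, with
coefficients in $\cO(\Gamma)$, which vanish on $Z_t$ and whose gradients span
the annihilator of $T_z\widehat Z_t$ for general $(t,z)$.

At a general point $(t,z)$, choose a tangent vector $(\partial_t,v)$ to the
total space of the family of cones. By generic smoothness
$T_z\widehat Y=T_z\widehat Z_t\oplus Kv$. Writing $\dot h_j=\partial_th_j$, we
have $\dot h_j+\nabla h_j\cdot v=0$ at $(t,z)$. Since $v\notin T_z\widehat Z_t$,
we may assume that $\dot h_0(t,z)\neq0$. The vectors
$$w_j=\dot h_0\nabla h_j-\dot h_j\nabla h_0\qquad(1\leq j\leq m)$$
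are then independent at $(t,z)$, and they annihilate both $T_z\widehat Z_t$ and
$v$. So they span the annihilator of $T_z\widehat Y$, which contains
$\nabla f(z)$. Their entries are forms of degree $2e-1$.

Fix a general $t$. Take a projective resolution $\widetilde Z\to Z_t$ on which
the span of the $w_j$ extends to a subbundle
$E\subseteq\cO_{\widetilde Z}^{2m+2}$ of rank $m$. Let $H$ be the pull-back of
the hyperplane class, so that $H^m=e$, and put $a=m(2e-1)$. The section
$w_1\wedge\dots\wedge w_m$ shows that $aH-c_1(E^\vee)$ is effective. The bundle
$E^\vee$ is globally generated. Hence $c_1(E^\vee)$ is nef, and both
$c_i(E^\vee)$ and $c_1(E^\vee)^i-c_i(E^\vee)$ are pull-backs of non-negative
combinations of Schubert classes. It follows that
\begin{equation}\label{chern}
0\leq c_i(E^\vee)H^{m-i}\leq c_1(E^\vee)^iH^{m-i}\leq a^ie .
\end{equation}

Now $\nabla f$ defines a section of $E((d-1)H)$, which vanishes nowhere because
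$X$ is smooth. The top Chern class of this bundle is thus zero. But
$d-1\geq2a$, and (\ref{chern}) gives
$$
\sum_{i=0}^m(-1)^ic_i(E^\vee)(d-1)^{m-i}H^{m-i}
\ \geq\ e(d-1)^m\Big(1-\sum_{i=1}^m2^{-i}\Big)>0,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Fix a degree $e'\leq e$. The integral subvarieties of $\pr^{2m+1}$ of dimension
$m$ and degree $e'$ have finitely many Hilbert polynomials (\cite{Gro}, \S2).
They are therefore parametrized by an open subset $B$ of a finite union of
Hilbert schemes, which we take with its reduced structure. By Proposition
\ref{rigid} the set $B_X$ contains no curve, so it is finite. Theorem
\ref{families} gives $\#B_X\cdot e'd^m\leq C\,d\cdot d^{2m}$. We conclude by
summing over $e'$.
\end{proof}

\begin{example}\label{sharp}
Suppose that $\chr K=0$ or $\chr K>d$. Divide the coordinates of $\pr^{2m+1}$
into $m+1$ pairs, and impose on each pair an equation $x_i=\zeta x_j$ with
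$\zeta^d=-1$. This produces $(2m+1)!!\,d^{m+1}$ distinct $m$-planes on the Fermat
hypersurface. So the exponents in Theorems \ref{main} and \ref{bounded} are
optimal.

The same is true in Theorem \ref{fano}, for all $1\leq k<n$. Put $c=n-k$, assume
that $a=d-2c+2$ is positive, and use coordinates
$y_0,\dots,y_k,x_1,\dots,x_c$. The form
$$
f=\sum_{i=1}^c(x_i^a-y_0^a)\,\mu_i,\qquad \mu_i=y_0^{2(c-i)}y_1^{2(i-1)},
$$
has degree $d$. It vanishes on the $a^c$ linear spaces of dimension $k$ defined
by $x_i=\zeta_iy_0$, with $\zeta_i^a=1$. On such a space, the forms $g_i$ of
Remark \ref{tangent} restrict to non-zero multiples of $y_0^{a-1}\mu_i$. They
have no linear syzygy, because the monomials $y_j\mu_i$ are all distinct. Thus
the Fano scheme has at least $(d-2c+2)^{n-k}$ isolated points.
\end{example}

\begin{example}\label{hermitian}
In characteristic $p$, the Fermat form of degree $d=p+1$ is a non-degenerate
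Hermitian form over $\mathbb F_{p^2}$. Its maximal isotropic subspaces give
$\prod_{i=0}^m(p^{2i+1}+1)$ distinct $m$-planes on a smooth hypersurface of
$\pr^{2m+1}$. This number is asymptotic to $d^{(m+1)^2}$. Hence the hypothesis
$\chr K>d$ in Theorem \ref{main} cannot be weakened to $\chr K\geq d-1$.
\end{example}

\begin{remark}
By Theorem \ref{main}, the quantity $\limsup_{d\to\infty}\nu_m(d)/d^{m+1}$ is
finite, and it is at least $(2m+1)!!$. We do not know its value for any $m$. In
particular, the question whether Fermat hypersurfaces are asymptotically
extremal is not answered here.
\end{remark}

\end{document}
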